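\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator*{\Ex}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\QIC}{\mathrm{QIC}}
\newcommand{\Q}{\mathrm{Q}^*}
\newcommand{\val}{\mathrm{val}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\Ent}{\mathrm{S}}
\newcommand{\Rel}{\mathrm{D}}
\newcommand{\Hol}{\mathrm{I}}
\newcommand{\Fid}{\mathrm{Fid}}
\newcommand{\coh}{\mathrm{coh}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\FF}{\mathbb{F}}
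\newcommand{\eps}{\varepsilon}
\newcommand{\bom}{\overline{\omega}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\begin{document}
\title{Quantum Information Complexity is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The information complexity of a two-party function is computable, by a theorem of
Braverman and Schneider. We show that its quantum counterpart is not. No algorithm
approximates the quantum information complexity of total Boolean functions, under a
given input distribution, to within a certain universal constant. This holds for zero
error and for every sufficiently small constant error. Consequently, amortized quantum
communication complexity with shared entanglement is uncomputable.

Our second main result concerns the ordinary bounded-error communication complexity,
with shared entanglement and any number of rounds. For partial functions with a bounded
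number of output bits, no algorithm approximates it to within a certain constant factor,
and no computable amount of entanglement suffices to come within that factor.

Both results follow from a reduction which associates a communication problem with a
graph. A quantum $3$-coloring of the graph solves the problem with one short message.
Conversely, every interactive protocol of nearly the same cost yields an approximate
quantum $3$-coloring.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Braverman and Schneider \cite{BS} gave an algorithm which computes the information
complexity of a function to any desired accuracy. For quantum information complexity,
defined by Touchette \cite{Tou}, no such algorithm has been found. We prove that there is
none. We first describe the problem and the idea of the solution. Precise definitions and
statements begin in Section \ref{sec:protocols}.

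\subsection*{The computability problem}

\subsubsection*{What is quantum information complexity?}
Alice holds $x$, Bob holds $y$, and Bob wants to know $f(x,y)$. The information
complexity of $f$ measures how much they must reveal to each other about their inputs.
Braverman and Rao \cite{BR} showed that it equals the number of bits per instance needed
to solve many independent instances at once. Touchette found the quantity which plays the
same role when the parties share entanglement and exchange qubits. It has become a
standard tool for lower bounds, for instance in the trade-off between rounds and
communication for disjointness \cite{BGKMT}.

\subsubsection*{Why is it hard to compute?}
Both quantities are infima over infinitely many protocols. The classical algorithm rests
on an effective bound on the number of rounds of a nearly optimal protocol. A quantum
protocol has a second unbounded parameter, the dimension of its registers and of the
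shared state. The lack of a bound on the latter is noted already in \cite{Tou}.

For non-local games, the theorem $\mathsf{MIP}^*=\mathsf{RE}$ \cite{JNVWY} rules out any
computable bound on the dimension. This has immediate consequences for the communication
complexity of \emph{relations}, because a game is a relation which the players try to
satisfy in silence. Games played with some communication are studied in
\cite{JK,HLM,AHL}. \emph{Functions} behave differently. Without communication Bob's output
does not depend on $x$, so entanglement is useless, and its effect has to be detected
inside a conversation of positive cost. Entanglement can save an exponential amount of
one-way quantum communication \cite{AKLN}, and uncomputability results have recently
appeared for channel capacities \cite{BMZ,UQC}. We know of no earlier uncomputability
result for the quantum information complexity, or the interactive communication
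complexity, of functions.

\subsection*{Our approach}

\subsubsection*{How does a coloring save communication?}
Fix a graph. Alice holds an edge and a proper $3$-coloring $z$ of its two endpoints. Bob
holds one of the endpoints and wants to learn its color. There are six possibilities for
$z$. However, sending $z$ is not enough, since Bob does not know which of the two
endpoints he holds. If the parties share a proper coloring of the whole graph, then six
messages do suffice: Alice sends the permutation of the colors which turns the shared
coloring of her edge into $z$. A \emph{quantum} coloring works just as well, as is familiar
from zero-error source coding \cite{BBLPS}. Culf and Mastel \cite{CM} proved that quantum
$3$-colorability is undecidable, even with a constant gap.

\subsubsection*{How does a protocol yield a coloring?}
We let Bob ask for a random function of $z$. He is told the edge, unless his function
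depends only on the color of a randomly chosen endpoint, in which case he is told only
that vertex. We then prove two inequalities for protocols which solve many instances. The
first says that $\log 6$ bits per instance are necessary, and that near this cost almost
all of the communication goes from Alice to Bob. The second says that such a protocol can
be turned into a strategy for the repeated coloring game. For this we fix the transcript,
and let Alice \emph{sample} an input $z$ which fits it. Parallel repetition finishes the
argument.

\subsection{Protocols and their costs}\label{sec:protocols}
Logarithms are to base $2$, and Hilbert spaces are finite dimensional unless stated
otherwise. Throughout the paper,
\[
k=\log 6 .
\]
In a \emph{protocol} $\Pi$, Alice and Bob start with their inputs and with a shared pure
state of arbitrary dimension, independent of the inputs. They apply local isometries and
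exchange registers $C_1,\dots,C_r$ according to a fixed schedule. At the end Bob measures
an output register. The \emph{communication cost} is $\sum_t\log\dim C_t$. For a partial
function $F$, let $\Q(F)$ be the least cost of a protocol which outputs $F(x,y)$ with
probability at least $2/3$ on every input in its domain.

Given a distribution $\mu$ on $X\times Y$, run $\Pi$ on the state
$\sum_{x,y}\sqrt{\mu(x,y)}\ket{x}\ket{y}\ket{x,y}_R$, where $R$ is held by neither party.
The \emph{quantum information cost} \cite{Tou} is
\[
\QIC(\Pi,\mu)=\frac12\sum_{t}\Hol(C_t:R\mid M_t),
\]
where $M_t$ consists of the registers held by the receiver of $C_t$ when it is sent. For
$f\colon X\times Y\to\{0,1\}$, the \emph{quantum information complexity}
$\QIC(f,\mu,\eps)$ is the infimum of this cost over the protocols which err with
probability at most $\eps$ when $(x,y)\sim\mu$. Let $\QIC_0(f,\mu)$ be the infimum over
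the protocols which never err on any input in $X\times Y$, even outside the support of
$\mu$. Thus $\QIC(f,\mu,\eps)\le\QIC_0(f,\mu)$.

\subsection{The main theorems}

\begin{thm}[Main Theorem I]\label{thm:I}
There are constants $\gamma,\eps_0>0$ and an algorithm which, given a Turing machine $M$,
outputs a total function $f\colon X\times Y\to\{0,1\}$ and a rational distribution $\mu$
on $X\times Y$, such that:
\begin{enumerate}
\item If $M$ halts, then $\QIC_0(f,\mu)\le k/2$.
\item If $M$ does not halt, then $\QIC(f,\mu,\eps_0)\ge k/2+\gamma$.
\end{enumerate}
In particular, no algorithm approximates $\QIC_0(f,\mu)$, or $\QIC(f,\mu,\eps)$ for a fixed
$\eps\in[0,\eps_0]$, to within $\gamma/3$.
\end{thm}

By \cite{Tou}, for $\eps>0$ the quantity $\QIC(f,\mu,\eps)$ is the amortized quantum
communication complexity of $f$ with error $\eps$ per instance. So the latter is
uncomputable as well.

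\begin{thm}[Main Theorem II]\label{thm:II}
There are constants $\gamma,N_0>0$ and an algorithm which, given a Turing machine $M$ and
an integer $N\ge N_0$, outputs a partial function $F$ with values in $\{0,1\}^{72}$, such
that:
\begin{enumerate}
\item If $M$ halts, then $\Q(F)\le\lceil kN/2\rceil$, and a single message suffices.
\item If $M$ does not halt, then $\Q(F)\ge (k/2+\gamma)N$.
\end{enumerate}
\end{thm}

Shared randomness can always be reduced to logarithmically many bits, at the price of a
small increase in the error, by Newman's theorem \cite{New}. The first corollary shows how
far entanglement is from this behavior. The second separates two models of entanglement by
a communication rate.

\begin{cor}\label{cor:dimension}
There is $\gamma'>0$ for which no computable function $d$ has the following property:
every partial function $F$ with values in $\{0,1\}^{72}$ has a protocol of error at most
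$1/3$ and cost at most $(1+\gamma')\Q(F)$, whose shared state has local dimension at most
$d(F)$.
\end{cor}

\begin{cor}\label{cor:commuting}
There are a Boolean function $f$, a distribution $\mu$ and constants $\gamma,\eps_0>0$ such
that for all large $N$ the following holds. If the parties may measure commuting operators
on a common, infinite dimensional, Hilbert space, then $N$ independent instances drawn from
$\mu$ can be solved without error by sending $\lceil kN/2\rceil$ qubits. With finite
dimensional entanglement, $(k/2+\gamma)N$ qubits are needed, even with interaction and with
error $\eps_0$ per instance.
\end{cor}

\begin{rem}
The functions in Theorem \ref{thm:II} are partial and have several output bits. We do not
know whether that theorem holds for total Boolean functions, nor whether the ratio between
the two cases, in either theorem, can be made arbitrarily large.
\end{rem}

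\subsection{Structure of the paper}
Section \ref{sec:prelim} collects the results that we quote. Section \ref{sec:functions}
defines the functions associated with a graph, states the completeness and soundness of
this construction (Theorem \ref{thm:values}), and deduces everything above. Completeness is
proved in Section \ref{sec:completeness}, and soundness in Section \ref{sec:soundness}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Quantum information}
We write $\Ent$ for von Neumann entropy and
$\Rel(\rho\|\sigma)=\tr\rho(\log\rho-\log\sigma)$. If $\rho$ is a state and $\sigma$ is
positive definite, then $\Rel(\rho\|\sigma)\ge-\log\tr\sigma$. For a random state
$\omega_h$ with mean $\bom$, its \emph{Holevo quantity} is
$\Hol(\omega_h)=\Ex_h\Rel(\omega_h\|\bom)$, the mutual information between $h$ and the
quantum system.

\begin{fact}\label{fact:entropy}\leavevmode
\begin{enumerate}
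\item If $\omega_h\le2^b\omega^*$ for all $h$ and some state $\omega^*$, then
$\Hol(\omega_h)\le b$.
\item If $h$ has independent components $h_i$, then
$\sum_i\Hol\big(\Ex[\omega_h\mid h_i]\big)\le\Hol(\omega_h)$.
\item \cite{AF} If two states on $AB$ are at trace distance $t$, then their conditional
entropies $\Ent(A|B)$ differ by $O(\sqrt t)$, with a constant depending only on $\dim A$.
\item \cite{Lie} For positive definite matrices $A,B,C$,
\[
\tr\exp(\ln A-\ln B+\ln C)\le\int_0^\infty\tr\big(A(B+u)^{-1}C(B+u)^{-1}\big)\,du .
\]
\end{enumerate}
\end{fact}

Suppose that a system $\mathsf A$ contains a register $Z$ with a fixed basis, and let
$\Delta$ be the dephasing of $Z$ in this basis. The \emph{coherence} of a state $\omega$ on
$\mathsf A$ is
\[
\coh_Z(\omega)=\Rel(\omega\|\Delta\omega)
=\Ent(\Delta\omega)-\Ent(\omega).
\]
This is a difference of two conditional entropies of $Z$, so Fact \ref{fact:entropy}(3)
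applies to it. If $\mathsf B$ purifies $\omega$ and $Z$ is measured, then
\begin{equation}\label{eq:coh}
\coh_Z(\omega)=\Ent(Z|\mathsf B).
\end{equation}
Indeed, the state on $\mathsf{AB}$ is pure both initially and given the outcome, so
$\Ent(\mathsf B)=\Ent(\omega)$ and $\Ent(Z\mathsf B)=\Ent(\Delta\omega)$.

The fidelity $\Fid(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$ is jointly concave, and does not
decrease under partial traces. By Uhlmann's theorem it is the largest overlap between
purifications. If $\rho'\le\Lambda\sigma$, then
$\Fid(\rho',\nu)\le\sqrt\Lambda\,\Fid(\sigma,\nu)$. Since $\arccos\Fid$ is a metric,
\begin{equation}\label{eq:triangle}
\Fid(\rho,\nu)\le\Fid(\rho',\nu)+\sqrt{1-\Fid(\rho,\rho')^2}.
\end{equation}

\begin{thm}[Substate theorem \cite{JRS}, in the form of \cite{JN}]\label{thm:substate}
For states $\rho,\sigma$ with $\Rel(\rho\|\sigma)<\infty$ and for $0<\eps<1$, there is a
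state $\rho'$ with $\Fid(\rho,\rho')^2\ge1-\eps$ and
$\rho'\le(1-\eps)^{-1}2^{(\Rel(\rho\|\sigma)+1)/\eps}\sigma$.
\end{thm}

A protocol \emph{solves $N$ instances of $(f,\mu)$ with error $\eps$} if, on inputs drawn
from $\mu^N$, it outputs $N$ bits and the expected number of wrong ones is at most
$\eps N$.

\begin{thm}[\cite{Tou}]\label{thm:compression}
For every $\theta>0$ and all large $N$, some protocol of communication cost at most
$(\QIC(f,\mu,\eps)+\theta)N$ solves $N$ instances of $(f,\mu)$ with error $\eps+\theta$.
\end{thm}

\subsection{Coloring games}
A \emph{weighted graph} $G=(V,E,\pi)$ is a finite loopless graph with oriented edges
$e=(e(0),e(1))$, together with a rational probability distribution $\pi$ of full support on
$E$. Let
\[
\cZ=\{z=(z(0),z(1))\in[3]^2\mid z(0)\ne z(1)\}
\]
be the set of the six proper colorings of an edge. The group $\mathrm{Sym}(3)$ acts simply
transitively on $\cZ$.

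\begin{defn}
In the \emph{edge--vertex game} of $G$, the referee samples $e\sim\pi$ and a uniform
$j\in\{0,1\}$. Alice receives $e$ and answers $z\in\cZ$. Bob receives $e(j)$ and answers
$c\in[3]$. They win if $z(j)=c$. We denote by $\val^*(G)$ the supremum of the winning
probability over strategies which use entanglement and no communication. We denote by
$\val^*(G^n)$ the corresponding probability of winning all of $n$ independent games played
in parallel.
\end{defn}

The \emph{defect} of $G$ is
\[
\df(G)=\inf\ \Ex_{e\sim\pi}\sum_{c\in[3]}\tau\big(P^{e(0)}_cP^{e(1)}_c\big),
\]
where the infimum is over projective measurements $(P^v_c)_{c\in[3]}$, $v\in V$, in a matrix
algebra with normalized trace $\tau$.

\begin{thm}[Culf--Mastel \cite{CM}]\label{thm:CM}
There are $\delta_0>0$ and an algorithm which, given a Turing machine $M$, outputs a
weighted graph $G_M$ such that $\df(G_M)=0$ if $M$ halts, and $\df(G_M)\ge\delta_0$
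otherwise.
\end{thm}

The reduction in \cite{CM}, which builds on \cite{JNVWY}, produces a succinct description of
the graph. We simply expand it. See also the independent work of Harris \cite{Har}. The
passage from the defect to $\val^*$ is standard, and we include it for completeness.

\begin{claim}\label{claim:defect}
We have $1-\val^*(G)\le13\,\df(G)$ and $\df(G)=O\big((1-\val^*(G))^{1/8}\big)$.
\end{claim}

\begin{proof}
For the first inequality, let the players share a maximally entangled state. On an edge with
measurements $P,Q$ at its endpoints, Alice measures $P$ and then $Q$. Bob uses the transpose
of the measurement at his vertex. Put $d_c=\tau(P_cQ_c)=\|P_cQ_c\|_2^2$. Alice's two colors
coincide with probability $\sum_c d_c$. Bob always agrees with her on the first endpoint. On
the second he disagrees with probability $\sum_{c''}\sum_{c\ne c'}\|P_cQ_{c''}P_{c'}\|_2^2$.
A term with $c''\in\{c,c'\}$ is at most $d_{c''}$. Otherwise
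$P_cQ_{c''}P_{c'}=-P_c(Q_c+Q_{c'})P_{c'}$, as in \cite{Ji}, and the term is at most
$2(d_c+d_{c'})$. So the sum is at most $12\sum_cd_c$.

For the second, take a projective strategy of value $1-\eps$, with state
$\sum_i\sqrt{\sigma_i}\ket i\ket i$, and let $\sigma=\mathrm{diag}(\sigma_i)$. On triples of
Hermitian matrices use the positive semidefinite form
$\langle A,B\rangle=\sum_c\tr(A_c\sigma^{1/2}B_c\sigma^{1/2})$. Let $B^v$ be Bob's
measurement, and let $A^{e,j}$ be the transpose of Alice's measurement of $z(j)$. These have
norm at most $1$, and $\Ex\langle A^{e,j},B^{e(j)}\rangle=1-\eps$. Hence
\[
\Ex\|A^{e,j}-B^{e(j)}\|^2\le2\eps,\qquad
\Ex\|A^{e,j}\|^2\ge1-2\eps,\qquad \Ex\|B^{e(j)}\|^2\ge1-2\eps .
\]
Since $A^{e,0}_c+A^{e,1}_c\le1$, we have
$\langle A^{e,0},A^{e,1}\rangle\le1-\|A^{e,j}\|^2$ for both $j$. It follows that
$\Ex\langle B^{e(0)},B^{e(1)}\rangle=O(\sqrt\eps)$.

Consider the synchronous game which, with equal probabilities, either sends $e(j)$ to both
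players and demands equal colors, or sends $e(j),e(1-j)$ and demands different colors. The
measurements $(B^v)^{T}$ and $B^v$ win it with probability $1-O(\sqrt\eps)$. We now use the
rounding theorem of \cite{Vid,MS}, as stated in \cite[Section 2]{CM}. It applies to a
synchronous game in which, given either question, the other one equals it with probability
at least $1/2$. It says that entangled value $1-\eps'$ implies value $1-O(\eps'^{1/4})$ for
finite dimensional tracial strategies. Such a strategy is a convex combination of strategies
in matrix algebras, so $\df(G)=O(\eps^{1/8})$.
\end{proof}

In the edge--vertex game, the questions and Alice's answer determine Bob's only winning
answer. Therefore the parallel repetition theorem for projection games applies.

\begin{thm}[Dinur--Steurer--Vidick \cite{DSV}]\label{thm:DSV}
For every $\delta_1>0$ there is $\kappa\in(0,1)$ such that $\val^*(G)\le1-\delta_1$ implies
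$\val^*(G^n)\le(1-\kappa)^{2n}$ for all $n$.
\end{thm}

\section{Functions associated with weighted graphs}\label{sec:functions}

\begin{defn}\label{defn:functions}
Let $G$ be a weighted graph, $\ell\ge1$, and $\Sigma=\FF_2^\ell$. The input sets are
\[
X=E\times\cZ,\qquad Y=\big(E\times\Sigma^{\cZ}\big)\sqcup\big(V\times\Sigma^{[3]}\big).
\]
For $x=(e,z)$ put
\[
f(x,y)=\begin{cases}
h(z) & y=(e,h),\\
g(z(j)) & y=(e(j),g)\text{ for some }j\in\{0,1\},\\
0&\text{otherwise.}
\end{cases}
\]
In the first two cases the pair $(x,y)$ is called \emph{compatible}.

To sample from the distribution $\mu$, choose independently $e\sim\pi$ and uniform
$j\in\{0,1\}$, $z\in\cZ$ and $h\in\Sigma^\cZ$. Let $x=(e,z)$ and
\[
y=y(e,j,h)=\begin{cases}
(e(j),g) & \text{if there is $g$ with $h(z')=g(z'(j))$ for all $z'\in\cZ$},\\
(e,h)&\text{otherwise.}
\end{cases}
\]
The pair is compatible, and $f(x,y)=h(z)$.

We denote by $(f_G,\mu_G)$ the Boolean function and the distribution obtained for $\ell=1$.
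We denote by $F_{G,N}$ the partial function $\sum_{i=1}^Nf(x_i,y_i)\in\Sigma$ obtained for
$\ell=72$. It is defined when all $N$ pairs are compatible.
\end{defn}

\begin{thm}\label{thm:values}\leavevmode
\begin{enumerate}
\item \textbf{Completeness}: If $\val^*(G)=1$, then $\QIC_0(f_G,\mu_G)\le k/2$. Moreover,
$\Q(F_{G,N})\le\lceil kN/2\rceil$ for all $N$, by a protocol with one message.
\item \textbf{Soundness}: For every $\delta_1>0$ there are $\gamma,\eps_1,N_0>0$ with the
following property. If $\val^*(G)\le1-\delta_1$ and $N\ge N_0$, then:
\begin{enumerate}
\item Every protocol which solves $N$ instances of $(f_G,\mu_G)$ with error $\eps_1$ has
communication cost at least $(k/2+\gamma)N$.
\item $\Q(F_{G,N})\ge(k/2+\gamma)N$.
\end{enumerate}
\end{enumerate}
\end{thm}

Before proving this theorem, we derive the results of the introduction from it.

\begin{proof}[Proof of Theorems \ref{thm:I} and \ref{thm:II}]
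By Theorem \ref{thm:CM} and Claim \ref{claim:defect}, there is a universal $\delta_1>0$ such
that $\val^*(G_M)=1$ if $M$ halts, and $\val^*(G_M)\le1-\delta_1$ otherwise. Apply Theorem
\ref{thm:values} to $G_M$. This gives Theorem \ref{thm:II} and clause (1) of Theorem
\ref{thm:I}. For clause (2), put $\eps_0=\eps_1/2$. Theorem \ref{thm:compression} and
soundness give $\QIC(f_{G_M},\mu_{G_M},\eps_0)+\theta\ge k/2+\gamma$ for every
$0<\theta\le\eps_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dimension}]
Take $\gamma'=\gamma/k$. Fix $N\ge N_0$ and an integer $q$ with
$(1+\gamma')\lceil kN/2\rceil\le q<(k/2+\gamma)N$. Suppose that $d$ exists, and let
$F=F_{G_M,N}$. Then $M$ halts if and only if $F$ has a protocol of error at most $1/3$ and
cost at most $q$, with a shared state of local dimension at most $d(F)$. After omitting
one dimensional messages, there are finitely many schedules of cost at most $q$. For each
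input, the memory needed after a step has dimension at most that of the previous memory
times those of the incoming and outgoing registers. So all dimensions are computably bounded,
and the existence of the protocol is a first order sentence over the reals. By Tarski's
theorem this would decide the Halting Problem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:commuting}]
We argue as in \cite{JNVWY}. The commuting operator value of a game is attained, is at least
$\val^*$, and is the limit of a computable non-increasing sequence \cite{NPA}. If it were less
than $1$ for $G_M$ whenever $M$ does not halt, then the non-halting machines could be
enumerated. So for some non-halting $M$, the edge--vertex game of $G_M$ has a perfect
commuting operator strategy. With this strategy, the basic protocol of Section
\ref{sec:completeness} makes no error on compatible pairs. The lower bound is clause (2a) of
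Theorem \ref{thm:values}.
\end{proof}

\section{Proving completeness}\label{sec:completeness}

Fix a projective strategy for the edge--vertex game. It defines the following \emph{basic
protocol}. On input $(e,z)$, Alice measures according to $e$ and obtains $z'\in\cZ$. She sends
the unique $s\in\mathrm{Sym}(3)$ with $s(z')=z$. On input $(v,g)$, Bob measures according to
$v$, obtains a color $c$, and outputs $g(s(c))$. On input $(e,h)$, he measures according to
$e(0)$ and then according to $e(1)$, obtains $c_0,c_1$, and outputs $h(s(c_0),s(c_1))$. If
$c_0=c_1$ he outputs $0$.

On a compatible pair, the output is right whenever Bob's colors agree with $z'$. For
projections $Q,Q'$ and a vector $\phi$ we have
$\|Q'Q\phi-\phi\|\le\|Q\phi-\phi\|+\|Q'\phi-\phi\|$, which controls the case of two
measurements. Since $\pi$ has full support, the error on every compatible pair tends to $0$
as the value of the strategy tends to $1$. Running $N$ copies, and sending the $N$
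permutations by superdense coding, proves $\Q(F_{G,N})\le\lceil kN/2\rceil$.

Now let $\ell=1$, and let $\eps$ be the error of the basic protocol under $\mu_G$. Alice keeps
a copy of $s$, so her message is classical and its information cost is at most $k/2$. We
remove all errors by the reflection protocol for AND of Jain, Radhakrishnan and Sen, which
is closely related to the Elitzur--Vaidman bomb tester (see \cite{BGKMT}).

Suppose that Alice holds a bit $u$ and Bob holds a bit $w$. Let $r$ be even and
$\theta=\pi/(4r)$. Bob prepares a qubit in the state $\ket0$, and they repeat the following $r$
times. If $w=1$, Bob reflects the qubit about $\cos\theta\ket0+\sin\theta\ket1$. He sends it to
Alice. If $u=1$, she reflects it about $\ket0$. She sends it back. If $u=w=1$, each round is a
rotation by $2\theta$, and the final state is $\pm\ket1$. Otherwise the state is always
$\ket0$ or $\cos2\theta\ket0+\sin2\theta\ket1$, and it ends as $\ket0$.

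Let $o$ be the output of the basic protocol. For every $x'\in X$, the parties run the AND
protocol with $u=\mathbf 1[x=x']$ and $w=\mathbf 1[f_G(x',y)\ne o]$. Bob flips $o$ if one of
the runs ends in $\pm\ket1$. The result equals $f_G(x,y)$ with certainty, on all of
$X\times Y$. Under $\mu_G$, each run has $u=w=1$ with probability at most $\eps$. So each
transmitted qubit $C$ has weight at most $\sin^22\theta+\eps$ on $\ket1$. Its information cost
is at most $\Ent(C)$. Writing $\mathrm H_2$ for binary entropy, we get for large $r$ and small
$\eps$ that
\[
\QIC_0(f_G,\mu_G)\le\frac k2+2r|X|\cdot\mathrm H_2\Big(\sin^2\frac{\pi}{2r}+\eps\Big).
\]
Let $\eps\to0$ and then $r\to\infty$. \qed

\section{Proving soundness}\label{sec:soundness}

Call a protocol an \emph{$(a,b)$-protocol} if Alice's messages have total cost $a/2$ and
Bob's have total cost $b/2$. For the protocol of the previous section, $a$ is about $kN$ and
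$b=0$. Soundness rests on three propositions. The first two hold for every graph. They say
that communication from Bob is an inefficient substitute for communication from Alice. The
third says that if Bob sends little, then Alice needs either a coloring or longer messages.

\begin{prop}\label{prop:amortized}
There is a universal constant $C$ such that, if an $(a,b)$-protocol solves $N$ instances of
$(f_G,\mu_G)$ with error $\eps$, then for some $d\ge0$,
\[
\frac aN\ge k-d\qquad\text{and}\qquad\frac bN\ge d+\frac{d^2}{100}-C\eps^{1/4}.
\]
\end{prop}

\begin{prop}\label{prop:oneshot}
If an $(a,b)$-protocol computes $F_{G,N}$ with error at most $1/3$, then
$a+b/2\ge kN-42$.
\end{prop}

From now on $e,j,z,h$ denote $N$-tuples, sampled coordinatewise as in Definition
\ref{defn:functions}. We write $h^{(l)}_i\colon\cZ\to\FF_2$ for the $l^{\rm th}$ bit of $h_i$,
and
\[
\chi^{(l)}_h(z)=(-1)^{\sum_ih_i^{(l)}(z_i)} .
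\]
For fixed $l$ and distinct $z$, these are distinct characters of the group of all $h$.

\begin{prop}\label{prop:extraction}
For all $\ell$ and $\delta_1>0$ there is $\delta>0$ with the following property. Suppose that
$\val^*(G)\le1-\delta_1$, and that an $(a,b)$-protocol, on inputs drawn from $\mu^N$, outputs
a bit $o$ with $\big|\Ex\,(-1)^o\chi^{(1)}_h(z)\big|\ge\lambda>0$. Then
\[
a+3b\ge(k+\delta)N-3\log(1/\lambda)-5 .
\]
\end{prop}

To apply the last proposition in the presence of errors, we use an elementary claim.

\begin{claim}\label{claim:parity}
For every $0<\theta<1/4$ there is $\eps>0$ such that the following holds for all large $N$. If
$\xi\in\{0,1\}^N$ is a random vector whose Hamming weight satisfies $\Ex|\xi|\le\eps N$, then
there is $J\subseteq[N]$ with
\[
|J|\ge(1-2\theta)N\qquad\text{and}\qquad
\Big|\Ex\,(-1)^{\sum_{i\in J}\xi_i}\Big|\ge2^{-\theta^2N-1}.
\]
\end{claim}

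\begin{proof}
The polynomial $P(t)=\Ex t^{|\xi|}$ is bounded by $1$ on the unit disc, and
$P(1/2)\ge2^{-\eps N}$ by Jensen's inequality. Let $L=[-1,-1+2\theta]$, and let $\nu>0$ be the
harmonic measure of $L$, seen from $1/2$, in the disc slit along $L$. Since $\log|P|$ is
subharmonic, $P(1/2)\le(\max_L|P|)^\nu$. With $\eps=\nu\theta^2$, we obtain $p\in[0,\theta]$
such that $|P(2p-1)|\ge2^{-\theta^2N}$.

Form $J$ by omitting each index independently with probability $p$. The average over $J$ of
$\Ex(-1)^{\sum_{i\in J}\xi_i}$ is $P(2p-1)$. By Hoeffding's inequality, the sets with
$|J|<(1-2\theta)N$ contribute at most $\exp(-2\theta^2N)$ in absolute value. For large $N$ this
is at most $2^{-\theta^2N-1}$.
\end{proof}

\begin{proof}[Proof of soundness in Theorem \ref{thm:values}]
We start with (b). The first output bit of a protocol for $F_{G,N}$ satisfies the hypothesis
of Proposition \ref{prop:extraction}, with $\ell=72$ and $\lambda=1/3$. Together with
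Proposition \ref{prop:oneshot}, this gives
\[
a+b=\tfrac45(a+b/2)+\tfrac15(a+3b)\ge(k+\delta/5)N-36 .
\]
The cost is $(a+b)/2$, so (b) holds for $\gamma\le\delta/20$ and large $N$.

For (a), let $\delta$ be given by Proposition \ref{prop:extraction} for $\ell=1$. Choose
$0<\theta<1/4$ with $(k+\delta)(1-2\theta)-3\theta^2>k+\delta/2$, and let $\eps_1$ be at most the
$\eps$ of Claim \ref{claim:parity}. Apply that claim to the vector of errors of an
$(a,b)$-protocol, and obtain a set $J$. By averaging, the inputs outside $J$ can be fixed so
that the lower bound on the bias persists. Let Bob output the sum of his answers in $J$. This
is a protocol for $|J|$ instances, and Proposition \ref{prop:extraction} gives, for large $N$,
\begin{equation}\label{eq:a3b}
a+3b\ge(k+\delta)(1-2\theta)N-3\theta^2N-8\ge(k+\delta/2)N .
\end{equation}
Suppose that $a+b\le(k+2\gamma)N$. The number $d$ of Proposition \ref{prop:amortized} then
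satisfies $b/N\le d+2\gamma$, and hence $d^2\le100(2\gamma+C\eps_1^{1/4})$. Therefore
\[
\frac{a+3b}N\le k+6\gamma+20\big(2\gamma+C\eps_1^{1/4}\big)^{1/2}.
\]
This contradicts \eqref{eq:a3b} once $\gamma$ and $\eps_1$ are small enough in terms of
$\delta$.
\end{proof}

It remains to prove the three propositions. We begin with the last one.

\subsection{From protocols to strategies}
The following normal form comes from the well known device of teleporting all messages and
guessing the transcript (cf.\ \cite{LLR}).

\begin{claim}\label{claim:form}
For every $(a,b)$-protocol there are a bipartite unit vector $\psi$ and contractions
$\alpha_x,\beta_y$, such that the final pure state on input $(x,y)$ is
\[
\Psi_{xy}=2^{(a+b)/2}(\alpha_x\otimes\beta_y)\psi ,
\]
and $\|(\alpha_x\otimes1)\psi\|^2=2^{-a}$ and $\|(1\otimes\beta_y)\psi\|^2=2^{-b}$ for all
$x,y$.
\end{claim}

\begin{proof}
Let $\psi$ consist of the shared state and of one maximally entangled pair for each message.
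Instead of sending a message of dimension $m$, the sender projects it, together with her or
his half of the pair, onto the maximally entangled vector. This moves the message to the
receiver's half and multiplies the state by $1/m$. Let $\alpha_x$ be the product of all of
Alice's operations on input $x$, and define $\beta_y$ likewise. The parties act on different
registers, which gives the formula for $\Psi_{xy}$. If only one party acts, each of its
projections still involves half of an untouched pair. So it multiplies the squared norm by
exactly $1/m^2$.
\end{proof}

We write $\langle O\rangle=\langle\psi,O\psi\rangle$. We use Bessel's inequality for operators:
if $O(t)$ is a Hermitian contraction for every $t\in\FF_2^n$, then its Fourier coefficients are
Hermitian, and the sum of their squares is $\Ex_tO(t)^2\le1$.

\begin{proof}[Proof of Proposition \ref{prop:extraction}]
Write $\chi=\chi^{(1)}$. After flipping $o$ if necessary, the bias is at least $\lambda$. Let $W$
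be Bob's observable $(-1)^o$, and put
\[
A^e_z=\alpha_{(e,z)}^*\alpha_{(e,z)},\qquad O_y=\beta_y^*W\beta_y,\qquad m=6^N2^{-a}.
\]
Then $0\le A^e_z\le1$, and $O_y$ is a Hermitian contraction. By Claim \ref{claim:form},
\begin{equation}\label{eq:signal}
\Ex_{e,j,h}\sum_z\chi_h(z)\big\langle A^e_z\otimes O_{y(e,j,h)}\big\rangle\ge\lambda m2^{-b}.
\end{equation}

\emph{Alice's measurement.} The operator $A^e=\sum_zA^e_z$ has $\langle A^e\otimes1\rangle=m$,
but its norm may be much larger. Let $K=2^{2b+4}/\lambda^2$, and let $P=P^e$ be the spectral
projection of $A^e$ on $[0,K]$. Then
\[
M^e_z=PA^e_zP/K\qquad\text{satisfies}\qquad M^e_z\ge0,\quad\sum_zM^e_z\le1 .
\]
We show that the truncation loses at most half of \eqref{eq:signal}. Fix $e,j$, and let
$\widetilde O_z=\Ex_h\chi_h(z)O_{y(e,j,h)}$. Then $\sum_z\widetilde O_z^2\le1$. Markov's
inequality gives $\|P^\perp\psi\|^2\le m/K$. For $\phi\in\{\psi,P\psi\}$ we have
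$\sum_z\|A^e_z\phi\|^2\le\langle\phi,A^e\phi\rangle\le m$. So by Cauchy--Schwarz,
\[
\Big|\sum_z\big\langle P^\perp\psi,(A^e_z\otimes\widetilde O_z)\phi\big\rangle\Big|
\le\Big(\sum_z\|\widetilde O_zP^\perp\psi\|^2\Big)^{1/2}\Big(\sum_z\|A^e_z\phi\|^2\Big)^{1/2}
\le\frac m{\sqrt K}=\frac{\lambda m2^{-b}}4 .
\]
Since $A^e_z-PA^e_zP=P^\perp A^e_z+PA^e_zP^\perp$, it follows from \eqref{eq:signal} that
\begin{equation}\label{eq:lower}
\Gamma:=\Ex_{e,j,h}\sum_z\chi_h(z)\big\langle M^e_z\otimes O_{y(e,j,h)}\big\rangle
\ge\frac{\lambda m2^{-b}}{2K}=\lambda^3\,2^{kN-a-3b-5}.
\end{equation}

\emph{Bob's measurement.} We bound $\Gamma$ from above by Fourier decoding, in the manner of
H\aa stad \cite{Has} (see \cite{TV} for the entangled setting). Let $T\subseteq[N]$ be the set of
coordinates in which Bob receives a vertex, say $y_i=(v_i,g_i)$. Each coordinate lies in $T$ with
probability $|\Sigma|^3/|\Sigma|^6=8^{-\ell}$, independently of the other coordinates and of
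$(e,j)$.

Condition on $T$, on $(e_i,j_i,h_i)$ for $i\notin T$, and on the bits $g_i^{(l)}$ for $i\in T$
and $l\ge2$. The pairs $(e_i,j_i)_{i\in T}$ are then distributed as in $|T|$ independent
edge--vertex games. The tuple $t=(g_i^{(1)})_{i\in T}$ is uniform and independent of them. Bob's
operator is a function $O(v,t)$ of $t$ and of his vertices $v=(v_i)_{i\in T}$. For $c\in[3]^T$
let
\[
\widehat O^v_c=\Ex_t\,(-1)^{\sum_{i\in T}t_i(c_i)}O(v,t),\qquad\text{so that}\qquad
\sum_c(\widehat O^v_c)^2\le1 .
\]
Put $c(z,j)=(z_i(j_i))_{i\in T}$. The factor of $\chi_h(z)$ which comes from the coordinates
outside $T$ is a sign that does not depend on $t$. Hence the conditional value of $\Gamma$ is at
most
\[
\Ex_{e,j}\sum_z\Big|\big\langle M^e_z\otimes\widehat O^v_{c(z,j)}\big\rangle\Big|
\le\Big(\Ex_{e,j}\sum_z\big\langle M^e_z\otimes(\widehat O^v_{c(z,j)})^2\big\rangle\Big)^{1/2},
\]
by Cauchy--Schwarz and $\sum_zM^e_z\le1$. Complete $(M^e_z)_z$ and $((\widehat O^v_c)^2)_c$ to
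measurements, and let Alice answer $(z_i)_{i\in T}$. This is a strategy for the repeated game, so
the last expression is at most $\val^*(G^{|T|})^{1/2}$. By Theorem \ref{thm:DSV},
\[
\Gamma\le\Ex_T(1-\kappa)^{|T|}=(1-8^{-\ell}\kappa)^N .
\]
Comparing with \eqref{eq:lower} proves the proposition, with $\delta=-\log(1-8^{-\ell}\kappa)$.
\end{proof}

\subsection{Interlude --- An entropy inequality}
For $h\colon\cZ\to\FF_2$, let $U_h$ be the diagonal unitary $\ket z\mapsto(-1)^{h(z)}\ket z$ on a
register $Z$ with basis $\cZ$. The quadratic term in the next lemma is what allows us to treat
Boolean functions.

\begin{lem}\label{lem:entropy}
Let $h\colon\cZ\to\FF_2$ be uniformly random. Let $\omega_h$ be states on a system containing $Z$,
such that $U_h\omega_hU_h=\omega_h$ for all $h$. Then
\[
\Hol(\omega_h)\ge\coh_Z(\bom)+\frac{\coh_Z(\bom)^2}{100}.
\]
\end{lem}

\begin{proof}
By mixing with the maximally mixed state and passing to the limit, we may assume that all
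$\omega_h$ are invertible. In this proof all quantities are measured in nats. Put
$\sigma=\Delta\bom=\Ex_hU_h\bom U_h$ and $d=\Rel(\bom\|\sigma)$. Define
\[
\Omega_h=\exp\big(\ln\bom-\ln\sigma+\ln(U_h\bom U_h)\big),\qquad t_h=\tr\Omega_h .
\]
The invariance of $\omega_h$ gives $\tr\omega_h\ln(U_h\bom U_h)=\tr\omega_h\ln\bom$. Therefore
\begin{equation}\label{eq:slack}
\Hol(\omega_h)-d=\Ex_h\tr\omega_h(\ln\omega_h-2\ln\bom+\ln\sigma)
=\Ex_h\Rel(\omega_h\|\Omega_h)\ge-\Ex_h\ln t_h .
\end{equation}
By Fact \ref{fact:entropy}(4),
\[
\Ex_ht_h\le\int_0^\infty\tr\big(\bom\,(\sigma+u)^{-1}\sigma(\sigma+u)^{-1}\big)\,du=1 .
\]
So the right hand side of \eqref{eq:slack} is at least $\Ex_h(t_h-1-\ln t_h)$, which is an
average of non-negative terms.

With probability $1/32$ the function $h$ is constant. In this case $U_h\bom U_h=\bom$, and so
$-\ln t_h\le\Rel(\bom\|\Omega_h)=-d$. Thus $t_h\ge\exp(d)$, and
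$t_h-1-\ln t_h\ge\exp(d)-1-d\ge d^2/2$. We conclude that $\Hol(\omega_h)\ge d+d^2/64$ in nats.
Passing to bits replaces $1/64$ by $(\ln2)/64>1/100$.
\end{proof}

\subsection{Proofs of Propositions \ref{prop:amortized} and \ref{prop:oneshot}}
As in the lower bounds for the inner product function \cite{CDNT,LT}, we run the protocol on a
superposition of inputs. Fix $e$ and $j$. The inputs are then functions of the independent uniform
variables $z$ and $h$. Denote the final state by $\Psi_{zh}$, and put
\[
\Psi_h=6^{-N/2}\sum_z\ket z_Z\otimes\Psi_{zh},\qquad
\Psi=|\Sigma|^{-3N}\sum_h\ket h_H\otimes\Psi_h .
\]
Let $\mathsf A$ consist of $Z=Z_1\cdots Z_N$ and Alice's final registers. Let $\mathsf B$ consist
of $H$ and Bob's final registers. Let $\omega_h$ be the marginal of $\Psi_h$ on $\mathsf A$. Its
mean $\bom$ is the marginal of $\Psi$ on $\mathsf A$.

\begin{claim}\label{claim:budgets}
We have
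\[
\Hol(\omega_h)\le b,\qquad\sum_i\coh_{Z_i}(\bom)\ge kN-a,\qquad
\Fid(\bom,\Delta\bom)^2\le2^{a-kN},
\]
where $\Delta$ dephases all of $Z$.
\end{claim}

\begin{proof}
By Claim \ref{claim:form}, the vector
$\phi=2^{a/2}6^{-N/2}\sum_z\ket z\otimes(\alpha_{(e,z)}\otimes1)\psi$ has norm $1$. The vector
$\Psi_h$ is obtained from $2^{b/2}\phi$ by a contraction on Bob's side. Hence
$\omega_h\le2^b\omega^*$, where $\omega^*$ is the marginal of $\phi$ on $\mathsf A$. Fact
\ref{fact:entropy}(1) gives the first inequality.

Now measure $Z$ in $\Psi$, and let $\rho_z$ be the state of $\mathsf B$ given the outcome. By the
same argument with the parties exchanged, $\rho_z\le2^a\rho^*$ for some state $\rho^*$. So
$\sum_i\Ent(Z_i|\mathsf B)\ge\Ent(Z|\mathsf B)\ge kN-a$, and \eqref{eq:coh} gives the second
inequality.

The bound on $\rho_z$ also shows that no measurement of $\mathsf B$ guesses $z$ with probability
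above $2^a/6^N$. On the other hand, $\Delta\bom$ has a purification in which the purifying system
holds a copy of $z$. By Uhlmann's theorem, an isometry on $\mathsf B$ takes $\Psi$ to a vector
whose overlap with this purification is $\Fid(\bom,\Delta\bom)$. Reading the copy then guesses $z$
with probability at least $\Fid(\bom,\Delta\bom)^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:amortized}]
Fix $e,j$. Let $\eps_i$ be the probability that the $i^{\rm th}$ output bit is wrong, and let
$\eps_i(h)$ be this probability given $h$. Let $W_i$ be the $\pm1$-valued observable of that bit,
and let $U_{h_i}$ act on $Z_i$. Then
\[
\|(U_{h_i}\otimes W_i)\Psi_h-\Psi_h\|^2=4\eps_i(h).
\]
Since $W_i$ is a unitary outside $\mathsf A$, this implies
$\|U_{h_i}\omega_hU_{h_i}-\omega_h\|_1\le4\sqrt{\eps_i(h)}$. Put
\[
\nu_{h_i}=\Ex[\omega_h\mid h_i],\qquad
\nu'_{h_i}=\tfrac12\big(\nu_{h_i}+U_{h_i}\nu_{h_i}U_{h_i}\big).
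\]
Then $\Ex\|\nu_{h_i}-\nu'_{h_i}\|_1\le2\sqrt{\eps_i}$, and Lemma \ref{lem:entropy} applies to
$\nu'_{h_i}$. The variable $h_i$ takes $64$ values, and $Z_i$ has dimension $6$. So by Fact
\ref{fact:entropy}(3), passing from $\nu'$ to $\nu$ changes both the Holevo quantity and the
coherence of the mean by $O(\eps_i^{1/4})$. Coherences lie in $[0,k]$. With
$d_i=\coh_{Z_i}(\bom)$, we obtain
\[
\Hol(\nu_{h_i})\ge d_i+\frac{d_i^2}{100}-C\eps_i^{1/4}
\]
for a universal $C$. By Fact \ref{fact:entropy}(2) and Claim \ref{claim:budgets}, we have
$\sum_i\Hol(\nu_{h_i})\le b$ and $\sum_id_i\ge kN-a$. Let $d$ be the average of $d_i$ over $i$ and
over $(e,j)$. Both inequalities of the proposition follow by averaging, using the convexity of
$t^2$ and the concavity of $t^{1/4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:oneshot}]
Fix any $e,j$. The $72$ tuples $h^{(l)}=(h_i^{(l)})_{i\le N}$ are independent. By Fact
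\ref{fact:entropy}(2) and Claim \ref{claim:budgets}, there is an $l$ for which the states
$\nu_t=\Ex[\omega_h\mid h^{(l)}=t]$ have Holevo quantity at most $b/72$. Let
$U_t=U_{t_1}\otimes\dots\otimes U_{t_N}$ act on $Z$, and put
\[
\rho=\Ex_t\proj t\otimes\nu_t,\qquad\sigma=\Ex_t\proj t\otimes\bom,\qquad
U=\sum_t\proj t\otimes U_t .
\]
Then $\Rel(\rho\|\sigma)\le b/72$.

Let $W$ be the $\pm1$-valued observable of the $l^{\rm th}$ output bit. That bit is right with
probability at least $2/3$, so $\langle\Psi_h,(U_t\otimes W)\Psi_h\rangle\ge1/3$ for $t=h^{(l)}$.
Uhlmann's theorem gives $\Fid(\omega_h,U_t\omega_hU_t)\ge1/3$. By joint concavity,
$\Fid(\rho,U\rho U)\ge1/3$.

Apply Theorem \ref{thm:substate} with $\eps=1/36$. It gives a state $\rho'\le\Lambda\sigma$, where
$\Lambda=\frac{36}{35}2^{b/2+36}$. By \eqref{eq:triangle},
\[
\frac16\le\Fid(\rho',U\rho U)\le\sqrt\Lambda\,\Fid(\sigma,U\rho U)
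=\sqrt\Lambda\,\Fid(U\sigma U,\rho)\le\sqrt\Lambda\,\Fid(\Delta\bom,\bom).
\]
In the last step we traced out $t$ and used $\Ex_tU_t\bom U_t=\Delta\bom$. Claim
\ref{claim:budgets} now gives $1\le36\Lambda\,2^{a-kN}\le2^{a+b/2+42-kN}$.
\end{proof}

\end{document}
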